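\documentclass[11pt]{amsart}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[a4paper, total={6in, 9in}]{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Monotonicity formulae for hypersurface flows]{Monotonicity formulae for fully nonlinear hypersurface flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all isotropic, homogeneous hypersurface flows whose shrinker equation is variational. The list contains new fully nonlinear flows which satisfy exact Gaussian identities extending Huisken's monotonicity formula. One family joins mean curvature flow to flow by the $n$-th root of the Gauss curvature, and its formula has a sign for every convex solution, compact or not. Another provides a concave speed on each G\aa rding cone, and its formula has a sign near every shrinker. Among flows which admit non-convex solutions, only mean curvature flow has a formula of this type with a sign everywhere.
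\end{abstract}

\maketitle

\section{Introduction}

Huisken's monotonicity formula \cite{Hui90} is what allows singularities and ancient solutions of mean curvature flow to be studied by way of self-similar solutions. Flows by other functions of the principal curvatures, such as those in \cite{And94} and \cite{BH17}, have had to be analysed without it. Lynch \cite{Lyn21} points to the lack of such a formula as a reason their singularities are not well understood, and his classification of convex Type I ancient solutions relies on barriers instead.

Here we ask which flows have an analogue of Huisken's formula, and give a complete answer for functionals whose first variation is of second order. The answer includes flows for which, as far as we know, no formula had been found.

Throughout, $n\geq 2$. Following \cite{Lyn21}, an \textbf{admissible speed} is a positive symmetric function $\gamma\in C^\infty(\Gamma)$ which is homogeneous of degree one and satisfies $\partial\gamma/\partial\lambda_i>0$, where $\Gamma\subset\mathbb{R}^n$ is an open, symmetric, convex cone. A \textbf{$\gamma$-flow} is a family of hypersurfaces $M_t\subset\mathbb{R}^{n+1}$ with velocity $-G\nu$. Here $\nu$ is the outward normal, $G=\gamma(\lambda)$, and $\lambda$ denotes the eigenvalues of the Weingarten map $A$. The flow is \textbf{convex} if $M_t=\partial\Omega_t$ with $\Omega_t$ open and convex, and \textbf{uniformly parabolic} if $\lambda/G$ stays in a compact subset of $\Gamma$. We write $\Gamma_+$ for the positive cone and $\sigma_k$ for the elementary symmetric polynomials, so that $\sigma_0=1$ and $\sigma_1=H$.

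The rescaled flow centred at $(x_0,t_0)$ is
\[\tilde M_s:=e^s(M_t-x_0),\qquad e^{-2s}=2(t_0-t).\]
It moves with outward normal speed $u-G$, where $u:=x\cdot\nu$. Its stationary solutions are called \textbf{shrinkers}. Huisken's formula says that the Gaussian area of $\tilde M_s$ is nonincreasing when $G=H$.

For $p\in\mathbb{R}$ let $(p)_k:=p(p-1)\cdots(p-k+1)$, with $(p)_0=1$, and define
\begin{equation}\label{eq:P}
P_p(\lambda,u):=\prod_{i=1}^n\Big(1-\lambda_i\frac{\partial}{\partial u}\Big)u^p=\sum_{k=0}^n(-1)^k(p)_k\,\sigma_k(\lambda)\,u^{p-k}.
\end{equation}
Our substitute for the Gaussian area is
\begin{equation}\label{eq:Theta}
\Theta_p(M):=\int_M\sum_{k=0}^n(-1)^kf_p^{(k)}(u)\,\sigma_k(\lambda)\,e^{-\frac{|x|^2}{2}}\,d\mu,\qquad f_p(u):=\int_0^\infty(u+v)^pe^{-uv-\frac{v^2}{2}}\,dv.
\end{equation}
These expressions make sense for $u>0$, and for all $u$ if $p$ is a positive integer. Since $f_1=1$, $\Theta_1$ is the Gaussian area, while $P_1=u-H$. The new speeds are the roots of $P_p(\lambda,\cdot)$.

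If $0<p\leq1$ and $\lambda\neq0$ has nonnegative entries there is exactly one positive root, which we denote $\gamma_p(\lambda)$. It extends to an admissible speed on a cone containing all such $\lambda$. For example, when $n=2$,
\[\gamma_p=\tfrac12\Big(pH+\sqrt{p^2H^2+4p(1-p)\sigma_2}\Big).\]
In general $\gamma_1=H$, and $p^{-1/n}\gamma_p$ converges on $\Gamma_+$ to a multiple of $\sigma_n^{1/n}$ as $p\to0$.

\begin{theorem}\label{thm:convex}
Let $0<p\leq1$ and let $M_t=\partial\Omega_t$ be a convex $\gamma_p$-flow, not necessarily compact, on an open interval of times $t<t_0$. Suppose $x_0\in\Omega_t$ throughout this interval. Then, for $s_1<s_2$,
\begin{align*}
\Theta_p(\tilde M_{s_1})-\Theta_p(\tilde M_{s_2})&=\int_{s_1}^{s_2}\!\int_{\tilde M_s}P_p(\lambda,u)(u-G)\,e^{-\frac{|x|^2}{2}}\,d\mu\,ds\\
&\geq\int_{s_1}^{s_2}\!\int_{\tilde M_s}u^{p-1}(u-G)^2\,e^{-\frac{|x|^2}{2}}\,d\mu\,ds.
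\end{align*}
\end{theorem}

Integer values of $p$ lead to flows of non-convex hypersurfaces. We denote the G\aa rding cones by $\Gamma_k:=\{\sigma_1>0,\dots,\sigma_k>0\}$.

\begin{theorem}\label{thm:garding}
Let $2\leq k\leq n$. For every $\lambda\in\mathbb{R}^n$ the polynomial $P_k(\lambda,\cdot)$ has real roots $\rho_1\leq\dots\leq\rho_k$. The root $\rho_1$ is a concave admissible speed on $\Gamma_k$, and $\rho_k$ is a convex admissible speed on $\Gamma_1$. If closed immersed hypersurfaces move with speed $G=\rho_j$, $j\in\{1,k\}$, then for every choice of centre,
\begin{equation}\label{eq:garding}
\frac{d}{ds}\Theta_k(\tilde M_s)=-\int_{\tilde M_s}(u-G)^2\prod_{i\neq j}(u-\rho_i)\,e^{-\frac{|x|^2}{2}}\,d\mu.
\end{equation}
If the flow is uniformly parabolic there is a $\delta>0$ such that the product has a fixed sign on $\{u\leq(1+\delta)G\}$ when $j=1$, and on $\{u\geq(1-\delta)G\}$ when $j=k$.
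\end{theorem}

For $k=2$ these speeds are $H-|A|$ and $H+|A|$. Note that \eqref{eq:garding} falls short of an unconditional monotonicity formula, since the integrand can change sign where the flow is far from self-similar. Our next results show this is unavoidable.

\subsection{Classification}

We now allow the velocity to be $-G^\alpha\nu$ for any $\alpha>0$. With $e^{-(1+\alpha)s}=(1+\alpha)(t_0-t)$, the rescaled flow has normal speed $u-G^\alpha$. Let $\mathcal J$ be the space of two-jets $(x,\nu,A)$ of hypersurfaces with $u>0$ and $\lambda\in\Gamma$, and set
\[\mathcal Z:=\{(x,\nu,A)\in\mathcal J:\gamma(\lambda)^\alpha=u\}.\]
We write $\delta_\varphi$ for the derivative under a variation with velocity $\varphi\nu$. A smooth function $E$ on an open subset of $\mathcal J$ is \textbf{variational} if the operator $\varphi\mapsto\delta_\varphi E$ is formally self-adjoint in $L^2(d\mu)$ on every hypersurface where it is defined. This is the classical Helmholtz condition. By the symmetry of second derivatives, it holds whenever there is a smooth functional $\Theta$ with $\delta_\varphi\Theta=-\int E\varphi\,d\mu$.

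We say the flow has a \textbf{variational shrinker equation} if $\mathcal Z$ is the zero set of a variational function defined in some neighbourhood of $\mathcal Z$. We say it \textbf{admits a Huisken formula} if there is a variational function $E$ on all of $\mathcal J$ with the same sign as $u-G^\alpha$. The latter means precisely that the integrand in
\[\frac{d}{ds}\Theta(\tilde M_s)=-\int_{\tilde M_s}E\,(u-G^\alpha)\,d\mu\]
is positive wherever the shrinker equation fails. No symmetry or particular form of $E$ is assumed, and nothing is required where $u\leq0$.

\begin{theorem}\label{thm:local}
Let $\gamma\in C^\infty(\Gamma)$ be an admissible speed and let $\alpha>0$. The flow with speed $G^\alpha$ has a variational shrinker equation if and only if one of the following holds.
\begin{enumerate}[(a)]
\item $\Gamma\subset\Gamma_+$ and $\gamma$ is a multiple of $(\sigma_n/\sigma_j)^{\frac{1}{n-j}}$ for some $0\leq j\leq n-1$.
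\item $\alpha=1$ and there are nonzero real constants $p$ and $b$ such that
\begin{equation}\label{eq:family}
\sum_{k=0}^n(p)_k\,\sigma_k(\lambda)\,(b\gamma(\lambda))^{-k}=0\qquad\text{for all }\lambda\in\Gamma.
\end{equation}
\end{enumerate}
\end{theorem}

The speeds in Theorems \ref{thm:convex} and \ref{thm:garding} satisfy \eqref{eq:family} with $b=-1$. On the other hand, the list does not contain $H^\alpha$ with $\alpha\neq1$, nor any power of $\sigma_k/\sigma_l$ with $l<k$ and $1<k<n$.

\begin{theorem}\label{thm:global}
Let $\gamma\in C^\infty(\Gamma)$ be an admissible speed and let $\alpha>0$. If $\Gamma\not\subset\Gamma_+$, the flow with speed $G^\alpha$ admits a Huisken formula if and only if $\alpha=1$ and $\gamma$ is a multiple of $H$. If $\Gamma=\Gamma_+$, it admits a Huisken formula if and only if, after multiplying $\gamma$ by a constant, one of the following holds.
\begin{enumerate}[(i)]
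\item $\gamma=(\sigma_n/\sigma_j)^{\frac1{n-j}}$ for some $0\leq j\leq n-1$.
\item $\alpha=1$ and $\gamma=\gamma_p$ for some $0<p\leq1$.
\item $\alpha=1$ and $\gamma$ is the unique positive solution of \eqref{eq:family} with $b=1$, for some $n-2<p<n-1$.
\end{enumerate}
\end{theorem}

Let us compare these results with earlier work. The flows in (i) and the case $p=1$ of (ii) are known to have monotone integrals. For the Gauss curvature and its powers this goes back to Firey \cite{Fir74}, and was developed by Guan-Ni \cite{GN17} and Andrews-Guan-Ni \cite{AGN16}. Andrews \cite{And97} found monotone quantities for a class of flows of convex hypersurfaces which includes the quotients in (i). To our knowledge the remaining formulae, and the classification, are new. There are also monotone quantities for closed convex solutions whose first variation has order four, such as Chow's entropy \cite{Cho91} and the recent entropy of Luo-Wei-Zhang-Zhou for the $\sigma_k$-flow \cite{LWZZ26}. These lie outside our definition, and Theorems \ref{thm:local} and \ref{thm:global} say nothing about them.

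Several of our ingredients are classical. The variation of curvature integrals was computed by Reilly \cite{Rei73}. That second-order Euler-Lagrange expressions are of Monge-Amp\`ere type is well known \cite{AD80}, and the inverse problem for Monge-Amp\`ere equations is treated in \cite{BGG03}. Integrals like \eqref{eq:Theta}, with Hermite polynomials in place of $f_p$, are Taylor's Gaussian Minkowski functionals \cite{Tay06}. The properties of $P_k$ follow from the Hermite-Poulain argument and G\aa rding's theory of hyperbolic polynomials \cite{Gar59}.

The proof of Theorem \ref{thm:local} runs as follows. The Helmholtz condition makes $E$ affine in each principal curvature. Parabolicity implies that, up to scale, at most one such polynomial vanishes on a level set of $\gamma$, so this polynomial is symmetric. What remains of the Helmholtz condition is then a recursion for its coefficients, which can be solved explicitly. The Gaussian weight is an outcome of this recursion.

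\subsection{Applications}

Xu-Jia Wang \cite{Wan11} showed that entire convex ancient solutions of mean curvature flow blow down to spheres or cylinders. Theorem \ref{thm:convex} yields the same conclusion for $\gamma_p$-flows. In contrast to \cite{Lyn21}, no Type I bound is assumed.

\begin{theorem}\label{thm:blowdown}
Let $0<p<1$ and let $\{M_t=\partial\Omega_t\}_{t\in(-\infty,0]}$ be a convex $\gamma_p$-flow with $\cup_{t\leq0}\,\Omega_t=\mathbb{R}^{n+1}$. Every positive sequence $a_j\to0$ has a subsequence along which the domains $a_j\Omega_{a_j^{-2}t}$, $t<0$, converge locally in the Hausdorff sense to the regions bounded by a family of homothetically shrinking round spheres or cylinders.
\end{theorem}

We also obtain a family of sharp inequalities. For a smooth bounded convex domain define
\[\Lambda_p(\Omega):=\sup\big\{\Theta_p(a(\partial\Omega-x_0)):x_0\in\Omega,\ a>0\big\}.\]
This is modelled on the Colding-Minicozzi entropy \cite{CM12}.

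\begin{corollary}\label{cor:entropy}
Let $0<p\leq1$. If $\Omega$ is a smooth bounded convex domain with $A>0$ and $B$ is a ball, then $\Lambda_p(\Omega)\geq\Lambda_p(B)$, with equality only if $\Omega$ is a ball.
\end{corollary}

\subsection{Outline}
Section \ref{sec:variation} contains the variational identity on which everything else rests. We prove Theorems \ref{thm:convex} and \ref{thm:garding} in Section \ref{sec:formulae}, and Theorems \ref{thm:local} and \ref{thm:global} in Section \ref{sec:classification}. The applications are in Section \ref{sec:ancient}. They use a regularity result for shrinkers, which is proven in Appendix \ref{app:regularity}.

\section{Variation of curvature integrals}\label{sec:variation}

The Newton tensors of a hypersurface are defined by $T_{-1}=0$ and
\begin{equation}\label{eq:newton}
T_k=\sigma_kI-T_{k-1}A,\qquad 0\leq k\leq n.
\end{equation}
They are symmetric and divergence-free, and $T_n=0$. With the convention $\sigma_{n+1}=0$, we have the formulae \cite{Rei73}
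\begin{equation}\label{eq:reilly}
\delta_\varphi\nu=-\nabla\varphi,\qquad\delta_\varphi(\sigma_k\,d\mu)=\big(-T_{k-1}^{ij}\nabla_i\nabla_j\varphi+(k+1)\sigma_{k+1}\varphi\big)\,d\mu.
\end{equation}
Given a function $a(x,\nu)$ on an open subset of $\mathbb{R}^{n+1}\times S^n$, we write $D_\nu a$ for its gradient along $S^n$ and $D_x^\top a$ for the projection of $D_xa$ to $\nu^\perp$. Along a hypersurface we then have $\nabla a=D_x^\top a+AD_\nu a$.

\begin{lemma}\label{lem:variation}
Let $a_0,\dots,a_n$ be smooth functions of $(x,\nu)$ and set $\Phi:=\sum a_k\sigma_k$. Then
\begin{equation}\label{eq:variation}
\delta_\varphi(\Phi\,d\mu)=\big(-\dv(\mathcal T\nabla\varphi)+V\cdot\nabla\varphi+\Phi'\varphi\big)\,d\mu,
\end{equation}
where
\[\mathcal T:=\sum_{k=1}^na_kT_{k-1},\qquad V:=\sum_{k=0}^{n-1}T_k(D_x^\top a_{k+1}-D_\nu a_k),\qquad\Phi':=\sum_{k=0}^n(ka_{k-1}+\nu\cdot D_xa_k)\sigma_k.\]
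Moreover, $\Phi$ is variational on an open set of two-jets if and only if, at the corresponding points $(x,\nu)$,
\begin{equation}\label{eq:helmholtz}
D_x^\top a_{k+1}=D_\nu a_k,\qquad0\leq k\leq n-1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:reilly},
\[\delta_\varphi(\Phi\,d\mu)=\Big(-\mathcal T^{ij}\nabla_i\nabla_j\varphi-\sum_k\sigma_kD_\nu a_k\cdot\nabla\varphi+\Phi'\varphi\Big)\,d\mu.\]
Using $\dv T_k=0$, \eqref{eq:newton} and $T_n=0$ we compute
\begin{equation}\label{eq:divT}
\dv\mathcal T=\sum_kT_{k-1}(D_x^\top a_k+AD_\nu a_k)=V+\sum_k\sigma_kD_\nu a_k,
\end{equation}
and \eqref{eq:variation} follows. Since $\delta_\varphi d\mu=H\varphi\,d\mu$, the operator $\varphi\mapsto\delta_\varphi\Phi$ is formally self-adjoint exactly when $V=0$. For fixed $(x,\nu)$, $V$ is a polynomial in $A$ whose $k$-th summand is homogeneous of degree $k$. If $V$ vanishes for an open set of $A$, each summand therefore vanishes identically. Taking $A=I$, so that $T_k=\binom{n-1}{k}I$, gives \eqref{eq:helmholtz}.
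\end{proof}

Let $q:=|x|^2/2$. When the $a_k$ are functions of $(q,u)$ we have $D_x^\top a_k=\partial_qa_k\,x^\top$ and $D_\nu a_k=\partial_ua_k\,x^\top$. Where $x^\top\neq0$, \eqref{eq:helmholtz} is then equivalent to
\begin{equation}\label{eq:radial}
\partial_qa_{k+1}=\partial_ua_k,\qquad0\leq k\leq n-1.
\end{equation}

\begin{corollary}\label{cor:ladder}
Given $b\neq0$ and a smooth function $f$ of one variable, set
\[\Phi_{b,f}:=e^{bq}\sum_{k=0}^nb^{-k}f^{(k)}(u)\,\sigma_k.\]
Then \eqref{eq:variation} holds for $\Phi=\Phi_{b,f}$ with $V=0$ and $\Phi'=\Phi_{b,f'+buf}$.
\end{corollary}

\begin{proof}
The functions $a_k=e^{bq}b^{-k}f^{(k)}$ satisfy \eqref{eq:radial}. Since $\nu\cdot D_x=\partial_u+u\partial_q$, the coefficient of $\sigma_k$ in $\Phi'$ is
\[e^{bq}b^{-k}\big(kbf^{(k-1)}+f^{(k+1)}+buf^{(k)}\big)=e^{bq}b^{-k}(f'+buf)^{(k)}.\qedhere\]
\end{proof}

The integrand of $\Theta_p$ is $\Phi=\Phi_{-1,f_p}$. Writing $f_p(u)=e^{u^2/2}\int_u^\infty v^pe^{-v^2/2}\,dv$ we see $f_p'-uf_p=-u^p$, so $\Phi'=-P_pe^{-q}$. Consequently, if a family of properly immersed hypersurfaces moves with normal speed $\varphi$ and $\eta\in C^\infty_c(\mathbb{R}^{n+1})$, then
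\begin{equation}\label{eq:localised}
\frac{d}{ds}\int\eta\,\Phi\,d\mu=-\int\eta\,P_p\,\varphi\,e^{-q}\,d\mu+\int\varphi\,\big(\Phi\,D\eta\cdot\nu-\dv(\mathcal T\nabla\eta)\big)\,d\mu.
\end{equation}
By \eqref{eq:divT}, the last integrand involves no derivatives of $A$.

\section{Monotonicity formulae}\label{sec:formulae}

\subsection{Convex solutions}

Fix $0<p\leq1$ and define
\[Q_p(z):=\sum_{k=1}^nd_k\sigma_k(z),\qquad d_k:=p(1-p)(2-p)\cdots(k-1-p)\geq0.\]
Then $P_p(\lambda,u)=u^p(1-Q_p(\lambda/u))$, so $\gamma_p$ is determined by $Q_p(\lambda/\gamma_p)=1$. The dual of a speed $\gamma$ is the function $\gamma_*(r):=\gamma(r_1^{-1},\dots,r_n^{-1})^{-1}$ on $\Gamma_+$.

\begin{lemma}\label{lem:speed}
The function $\gamma_p$ extends to an admissible speed on a cone containing $\overline\Gamma_+\setminus\{0\}$. On this last set we have $pH\leq\gamma_p\leq H$. The dual of $\gamma_p$ is concave, strictly so in non-radial directions, and tends to zero at $\partial\Gamma_+$.
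\end{lemma}

\begin{proof}
On $\overline\Gamma_+$ we have $\partial Q_p/\partial z_i\geq p$, and $Q_p(0)=0$. Hence $\gamma_p$ is well defined, and by the implicit function theorem it extends to an admissible speed on $\{\min_i\lambda_i+\varepsilon H>0\}$ for small $\varepsilon>0$. For $z\in\overline\Gamma_+$ we have $Q_p(z)\geq p\sigma_1(z)$, and if $\sigma_1(z)=1$ then
\[Q_p(z)\leq\sum_{k=1}^\infty\frac{d_k}{k!}=1,\]
by the binomial series for $1-(1-y)^p$. This gives the two bounds. The lower bound shows that the dual vanishes at $\partial\Gamma_+$.

The set where the dual is at least one is $\{r:Q_p(r_1^{-1},\dots,r_n^{-1})\leq1\}$. The function appearing here is a nonnegative combination of the log-convex monomials $(r_{i_1}\cdots r_{i_k})^{-1}$, and the terms with $k=1$ make its Hessian positive definite. The set is therefore convex, and its boundary has positive curvature. The concavity statement follows by homogeneity.
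\end{proof}

In particular, every convex $\gamma_p$-flow is uniformly parabolic and satisfies $|A|\leq G/p$. We can therefore use the interior estimate \cite[Corollary 2.2]{Lyn21}. It implies that if the flow exists on $[t-K^2r^2,t]$ and $B(0,r)\subset\Omega_t$, then
\begin{equation}\label{eq:interior}
|A|(x,t)\leq C(n,p)\,(1+K^{-1})\,r^{-1}(1+|x|/r)^3\qquad\text{for all }x\in M_t.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
For $s\in[s_1,s_2]$ the hypersurfaces $\tilde M_s$ enclose a fixed ball $B(0,c)$, so $c\leq u\leq|x|$. By \eqref{eq:Theta}, each derivative of $f_p$ grows at most linearly on $[c,\infty)$. By \eqref{eq:interior}, $|A|$ grows at most polynomially in $|x|$, uniformly in $s$. Finally, by convexity, the area of $\tilde M_s\cap B(0,R)$ is at most $C(n)R^n$.

We apply \eqref{eq:localised} with $\varphi=u-G$ and a standard cutoff $\eta$ which equals one on $B(0,R)$. Every integrand is bounded by a fixed polynomial in $|x|$ times $e^{-q}$, and the last one vanishes in $B(0,R)$. Integrating in $s$ and sending $R\to\infty$ gives the identity.

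For the inequality, set $w_k:=d_k\sigma_k(\lambda)G^{-k}$ and $y:=G/u$. The $w_k$ are nonnegative and sum to one, so
\begin{equation}\label{eq:weights}
P_p(\lambda,u)=u^p\sum_{k=1}^nw_k(1-y^k).
\end{equation}
Since $(1-y^k)(1-y)\geq(1-y)^2$ for $y\geq0$, we obtain $P_p(\lambda,u)(u-G)\geq u^{p-1}(u-G)^2$.
\end{proof}

\subsection{Flows on the G\aa rding cones}

\begin{lemma}\label{lem:roots}
Let $1\leq k\leq n$ and $\lambda\in\mathbb{R}^n$. The roots of $P_k(\lambda,\cdot)$ are real. Each nonzero root is simple and has positive derivative with respect to every $\lambda_i$. All of the roots are positive if and only if $\lambda\in\Gamma_k$.
\end{lemma}

\begin{proof}
Let $g$ be a polynomial of degree $k$ with real roots, $d$ of which are distinct, and let $c\neq0$. A root of $g$ of multiplicity $m$ is a root of $g-cg'$ of multiplicity $m-1$. This accounts for $k-d$ roots of $g-cg'$. The function $g'/g$ decreases strictly between its poles and vanishes at infinity, so it equals $1/c$ at $d$ further real points. Thus $g-cg'$ has real roots, and its multiple roots are also multiple roots of $g$. Starting from $g=u^k$, we find that $P_k(\lambda,\cdot)$ has real roots and that only zero can be a multiple root.

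Now let $\rho\neq0$ be a root and write $P_k=g-\lambda_ig'$, where $g$ is obtained from $P_k$ by setting $\lambda_i=0$. We have $g'(\rho)\neq0$, since otherwise $\rho$ would be a multiple root of $g$. At $u=\rho$,
\[g'\,\partial_uP_k=(g')^2-gg''>0.\]
Indeed, this is clear if $g(\rho)=0$, and otherwise follows from $(g'/g)'<0$. Hence $\partial\rho/\partial\lambda_i=g'/\partial_uP_k>0$.

Finally, by \eqref{eq:P}, the $j$-th elementary symmetric polynomial of the roots is $(k)_j\sigma_j(\lambda)$. A list of real numbers is positive exactly when all of its elementary symmetric polynomials are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:garding}]
By Lemma \ref{lem:roots}, $\rho_1$ is admissible on $\Gamma_k$. The roots sum to $kH$, so $\rho_k$ is positive, and hence admissible, on $\Gamma_1$. The lemma also shows that the homogeneous polynomial $P_k$ on $\mathbb{R}^n\times\mathbb{R}$ is hyperbolic in the direction $(0,1)$. By G\aa rding's theorem \cite{Gar59}, its smallest root is a concave function of $\lambda$ and its largest root is convex.

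To obtain \eqref{eq:garding} we insert $P_k=\prod_i(u-\rho_i)$ and $\varphi=u-G$ into \eqref{eq:localised}, with $\eta=1$ near $\tilde M_s$. Since $G$ is a simple root, on a compact subset of the relevant cone there is a $\delta>0$ such that $\rho_2>(1+\delta)\rho_1$ if $j=1$, or $\rho_{k-1}<(1-\delta)\rho_k$ if $j=k$. This proves the last claim.
\end{proof}

\section{Classification}\label{sec:classification}

In this section $\gamma\in C^\infty(\Gamma)$ is any admissible speed, and
\[S:=\{z\in\Gamma:\gamma(z)=1\}.\]
Being symmetric and convex, $\Gamma$ contains a multiple of $(1,\dots,1)$, and by Euler's relation this multiple is positive. Let $z_*$ be the point of $S$ on the positive diagonal. We call a polynomial \textbf{multi-affine} if it has degree at most one in each variable. The following lemma is where parabolicity enters.

\begin{lemma}\label{lem:multiaffine}
Let $Q$ be a nonzero multi-affine polynomial which vanishes on $S$. Then $DQ\neq0$ everywhere on $S$. Moreover, $Q$ is unique up to a constant factor and has the form $\sum_{k=0}^nc_k\sigma_k$, where at least two of the $c_k$ are nonzero.
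\end{lemma}

\begin{proof}
Fix $z\in S$ and let $\hat Q(\zeta)$ be the nonzero homogeneous part of $Q(z+\zeta)$ of lowest degree. It is multi-affine and vanishes on the tangent space to $S$ at $z$, so it is divisible by the linear form $\sum_i\frac{\partial\gamma}{\partial\lambda_i}(z)\zeta_i$. This form already has degree one in every variable, so the quotient is constant. That is, $DQ(z)\neq0$.

Consequently, a multi-affine polynomial vanishing on $S$ is determined by its gradient at $z_*$, which is a multiple of $D\gamma(z_*)$. This proves uniqueness. Permutations of the variables preserve $S$, $z_*$ and $D\gamma(z_*)$, so they preserve $Q$. A symmetric multi-affine polynomial is a combination of the $\sigma_k$. The last claim holds because $Q(z_*)=0$ while every $\sigma_k(z_*)$ is positive.
\end{proof}

\begin{proposition}\label{prop:structure}
Suppose $E$ is variational in a neighbourhood of $\mathcal Z$ and has zero set $\mathcal Z$. Then there is a polynomial $Q$ as in Lemma \ref{lem:multiaffine} and a smooth positive function $m$ on $\{(x,\nu):x\cdot\nu>0\}$ such that, near $\mathcal Z$,
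\begin{equation}\label{eq:structure}
E(x,\nu,A)=m(x,\nu)\,Q(u^{-1/\alpha}\lambda).
\end{equation}
If $E$ is variational on all of $\mathcal J$, then \eqref{eq:structure} holds on $\mathcal J$.
\end{proposition}

\begin{proof}
Let $E^{ij}$ and $E^{ij,kl}$ denote derivatives of $E$ with respect to $A$. The variation of $(x,\nu,A)$ involves only $A$ and the derivatives of $\varphi$ up to order two, so
\[\delta_\varphi E=-E^{ij}\nabla_i\nabla_j\varphi-B^i\nabla_i\varphi+C\varphi,\]
where $B$ and $C$ depend only on $(x,\nu,A)$. Self-adjointness means $\nabla_jE^{ij}=B^i$. The only term in this identity which contains $\nabla A$ is $E^{ij,kl}\nabla_jA_{kl}$. At a point with prescribed two-jet, $\nabla A$ may be any totally symmetric tensor. Comparing $\nabla A=0$ with $\nabla A=\xi\otimes\xi\otimes\xi$, we find
\[E^{ij,kl}\xi_i\xi_j\xi_k\xi_l=0\qquad\text{for all }\xi.\]
That is, $E$ is affine in $A$ along rank-one directions. Since the symmetric matrices have a basis of rank-one matrices, $E(x,\nu,\cdot)$ is locally a polynomial. The fibres of $\mathcal Z$ and $\mathcal J$ over $(x,\nu)$ are connected, being images of $SO(n)\times S$ and $SO(n)\times\Gamma$. Hence $E(x,\nu,\cdot)$ agrees with a single polynomial near the fibre of $\mathcal Z$, and on the whole fibre of $\mathcal J$ if $E$ is variational there.

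Fix an orthonormal basis of $\nu^\perp$ and evaluate this polynomial on the diagonal matrix with entries $u^{1/\alpha}z$. The result is a multi-affine polynomial in $z$ which vanishes on $S$. It is nonzero at $\tau z_*$ for $\tau\neq1$ close to one. By Lemma \ref{lem:multiaffine} it equals $mQ$, where $Q$ is fixed and $m\neq0$. From
\[m=E\big(x,\nu,u^{1/\alpha}\tau\,\gamma(1,\dots,1)^{-1}I\big)\big/Q(\tau z_*)\]
we see that $m$ is independent of the basis and smooth in $(x,\nu)$. The set $\{x\cdot\nu>0\}$ is connected, so after possibly changing the sign of $Q$ we have $m>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose the shrinker equation is variational, and let $m$ and $Q=\sum c_k\sigma_k$ be as in Proposition \ref{prop:structure}. By Lemma \ref{lem:variation}, the functions $a_k=c_k\,m\,u^{-k/\alpha}$ satisfy \eqref{eq:helmholtz}. These equations are linear in $m$ and invariant under $O(n+1)$. Averaging over this group, we may assume that $m$ is a positive function of $(q,u)$. In the region $2q>u^2$, where $x^\top\neq0$, equation \eqref{eq:radial} becomes
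\begin{equation}\label{eq:recursion}
b\,c_{k+1}=(p-k)\,c_k,\qquad0\leq k\leq n-1,
\end{equation}
where $b$ and $p$ are the functions
\[b:=\alpha\,u^{1-1/\alpha}\,\partial_q\log m,\qquad p:=\alpha\,u\,\partial_u\log m.\]

Suppose first that $b$ vanishes at some point. Then \eqref{eq:recursion} shows that at most one of $c_0,\dots,c_{n-1}$ is nonzero, so $Q=c_j\sigma_j+c_n\sigma_n$ with $j<n$ and $c_jc_n<0$. Thus $\sigma_n=c\,\sigma_j\gamma^{n-j}$ on $\Gamma$ for some $c>0$. If $\Gamma$ met $\partial\Gamma_+$ it would contain a point where $\sigma_n=0<\sigma_j$, which is impossible. Hence $\Gamma\subset\Gamma_+$ and we are in case (a).

If $b$ never vanishes, \eqref{eq:recursion} gives
\begin{equation}\label{eq:coefficients}
c_k=c_0\,(p)_k\,b^{-k}.
\end{equation}
At least two coefficients are nonzero, so $c_0\neq0$ and $p\neq0$. Because $n\geq2$, we have the relations
\[\frac{c_0c_2}{c_1^2}=1-\frac1p,\qquad\frac{c_1}{c_0}=\frac pb,\]
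which show that $p$ and $b$ are constant. Equating the mixed derivatives of $\log m$ yields
\[\partial_u\big(b\,u^{1/\alpha-1}\big)=\partial_q\big(p\,u^{-1}\big)=0,\]
so $\alpha=1$. Since $Q$ vanishes on $S$, \eqref{eq:coefficients} implies \eqref{eq:family}, and we are in case (b).

Conversely, in the two cases we take
\begin{equation}\label{eq:examples}
E=c\,\sigma_j-u^{-(n-j)/\alpha}\sigma_n\qquad\text{and}\qquad E=\Phi_{b,u^p},
\end{equation}
respectively. Both satisfy \eqref{eq:radial}, so they are variational. Both have the form \eqref{eq:structure} with $Q$ vanishing on $S$. By Lemma \ref{lem:multiaffine}, $Q$ has no other zeros near $S$, so $E$ has no other zeros near $\mathcal Z$.
\end{proof}

Each function in \eqref{eq:examples} is the first variation of an explicit integral. In case (b) this is $\int\Phi_{b,f}\,d\mu$, where $f'+buf=u^p$. In case (a) it is $\frac cj\int\sigma_{j-1}\,d\mu-\int F(u)\sigma_n\,d\mu$, where $F'=u^{-(n-j)/\alpha}$, and the first term is replaced by $c$ times the enclosed volume when $j=0$.

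\begin{proof}[Proof of Theorem \ref{thm:global}]
By Proposition \ref{prop:structure} and the preceding proof, the flow admits a Huisken formula if and only if we are in case (a) or (b) and the polynomial $Q=\sum c_k\sigma_k$ can be normalised so that
\begin{equation}\label{eq:sign}
Q\text{ has the same sign as }1-\gamma\text{ throughout }\Gamma.
\end{equation}

Suppose $\Gamma\not\subset\Gamma_+$ and \eqref{eq:sign} holds. For $z\in\Gamma$ we have $Q(\tau z)<0$ when $\tau$ is large, so $c_n\sigma_n\leq0$ on $\Gamma$. But $\Gamma$ meets $\partial\Gamma_+$, so $\sigma_n$ takes both signs on $\Gamma$. Hence $c_n=0$, which puts us in case (b) with $p\in\{1,\dots,n-1\}$. By \eqref{eq:coefficients} and Lemma \ref{lem:roots}, the polynomial $\tau\mapsto Q(\tau,\dots,\tau)$ has $p$ distinct real roots, all of the same sign. According to \eqref{eq:sign} it has exactly one positive root. Thus $p=1$ and $\gamma$ is a multiple of $H$. The converse is Huisken's formula.

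Now suppose $\Gamma=\Gamma_+$ and \eqref{eq:sign} holds. We claim there are no indices $j<l$ with $c_j<0<c_l$. Otherwise, let $z$ have its first $j$ entries equal to $\tau$ and the rest zero, and let $z'$ have its first $l$ entries equal to $\tau$ and the rest zero. For large $\tau$ we have $Q(z)<0<Q(z')$. This persists after adding a small positive number to every entry of both vectors. Then \eqref{eq:sign} gives $\gamma(z)>1>\gamma(z')$, contradicting the monotonicity of $\gamma$.

The nonzero coefficients therefore change sign exactly once. Case (a) is (i), so consider case (b), where $c_{k+1}=c_k(p-k)/b$. Multiplying $\gamma$ by a constant, we may assume $b=\pm1$. If $b=-1$, the sign changes from $c_k$ to $c_{k+1}$ exactly when $k<p$, so $0<p\leq1$ and we obtain (ii). If $b=1$ and $p$ is a positive integer, there is no change of sign. If $b=1$ and $p$ is not a positive integer, the sign changes exactly when $k>p$, so $n-2<p<n-1$ and we obtain (iii).

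Conversely, \eqref{eq:sign} is clear in cases (i) and (ii). In case (iii) the coefficients $c_k=(p)_k$ are positive for $k<n$, while $c_n<0$, and
\[\frac{Q(z)}{\sigma_n(z)}=c_n+\sum_{k=0}^{n-1}c_k\,\sigma_{n-k}(z_1^{-1},\dots,z_n^{-1}).\]
This function has negative partial derivatives on $\Gamma_+$, and decreases from $+\infty$ to $c_n$ along each ray. Hence \eqref{eq:family} defines an admissible speed on $\Gamma_+$, and \eqref{eq:sign} holds.
\end{proof}

\section{Convex ancient solutions}\label{sec:ancient}

We will use the following known results. Their hypotheses hold for $\gamma_p$ by Lemma \ref{lem:speed}, together with the observation that setting some principal curvatures to zero turns $\gamma_p$ into the speed $\gamma_p$ of a lower dimension.

\begin{enumerate}[(A)]
\item For a uniformly parabolic convex flow $\{\partial\Omega_t\}_{t\in(-\infty,0]}$, the cone $\lim_{a\to0}a\Omega_0$ has empty interior \cite[Proposition 2.3]{Lyn21}.
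\item If such a flow also satisfies $\cup_t\,\Omega_t=\mathbb{R}^{n+1}$, there is a $\kappa>0$ such that at each point of $\partial\Omega_t$ there is an interior tangent ball of radius $\kappa/G$. This is due to Sheng-Zhu \cite[Theorem 1.1]{SZ26}.
\item Suppose the restriction of $\gamma$ to each face of $\Gamma_+$ has a dual which is strictly concave in non-radial directions. Then a connected, uniformly parabolic, convex ancient $\gamma$-flow has the form $\mathbb{R}^m\times N_t$, where $m\geq0$ and $N_t$ has positive second fundamental form \cite[Proposition A.2]{Lyn21}.
\item If $\gamma_*$ is concave and vanishes at $\partial\Gamma_+$, the $\gamma$-flow of any closed convex hypersurface with $A>0$ contracts to a point, and the rescaled flow centred there converges smoothly to the round shrinker. This is due to Andrews-McCoy-Zheng \cite{AMZ13}, and for curves to Gage-Hamilton \cite{GH86}.
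\end{enumerate}

We first use the variational structure to classify convex shrinkers.

\begin{lemma}\label{lem:shrinkers}
Let $K\neq\mathbb{R}^{n+1}$ be a closed convex set with the origin in its interior. If $\partial K$ is smooth and satisfies $Q_p(\lambda/u)=1$, then it is a round sphere or cylinder.
\end{lemma}

\begin{proof}
The equation says $\lambda\neq0$ and $G=u$. In particular $K$ is not a slab, so $\partial K$ is connected, and $\sqrt{-2t}\,\partial K$ is a convex ancient $\gamma_p$-flow. By (C), $K=\mathbb{R}^m\times K'$, where $\partial K'$ has positive second fundamental form. By (D), it is enough to show that $K'$ is compact.

If not, $K'$ contains a ray with some direction $e$. The function $v:=\nu\cdot e$ is then nonpositive on $\partial K$. It is not identically zero, because the Gauss map of $\partial K'$ is open. Let $J\varphi:=\delta_\varphi(P_pe^{-q})$. Since $P_p=0$ on $\partial K$, Corollary \ref{cor:ladder} with $b=-1$ and $f=u^p$ shows that
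\[J\varphi=-\dv(\mathcal T\nabla\varphi)+\Phi'\varphi.\]
Set $W:=e^{-q}\partial_uP_p$, which is positive on $\partial K$. Translation in the direction $e$ has normal speed $v$, fixes $\lambda$, and changes $u$ at the rate $v$. Dilation has normal speed $u$, and changes $(\lambda,u)$ at the rate $(-\lambda,u)$. As $P_p$ is homogeneous and vanishes along $\partial K$, we conclude
\[Jv=Wv,\qquad Ju=2Wu.\]
Therefore
\[Wuv=vJu-uJv=\dv\big(\mathcal T(u\nabla v-v\nabla u)\big).\]
On $\partial K$ the function $u$ has a positive lower bound, and $p|A|\leq u\leq|x|$. The vector field on the right is thus bounded by a polynomial times $e^{-q}$, and so $\int_{\partial K}Wuv\,d\mu=0$. This contradicts the sign of $v$.
\end{proof}

From now on $\{\partial\Omega_t\}_{t\in(-\infty,0]}$ is as in Theorem \ref{thm:blowdown}. We translate so that $0\in\Omega_0$ and set $d(t):=\dist(0,M_t)$.

\begin{lemma}\label{lem:distance}
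There are positive constants $c$ and $C$ such that $c\sqrt{-t}\leq d(t)\leq C\sqrt{-t}$ for all $t\leq-1$.
\end{lemma}

\begin{proof}
Since $\gamma_p\leq H$, the squared radius of a sphere decreases at a rate of at most $2n$. The avoidance principle gives $d(t)^2\leq d(0)^2-2nt$, and hence the upper bound.

If the lower bound fails, there are times $t_j\to-\infty$ such that $\varepsilon_j:=d(t_j)/\sqrt{-t_j}\to0$. Rescale the flow parabolically by $a_j=1/\sqrt{-t_j}$. The distance to the origin is locally Lipschitz in time, and at almost every time its derivative is the value of $-G$ at a nearest point. So at some time in $(-1,0)$ the rescaled flow has a point $x$ with $|x|\leq\varepsilon_j$ and $G\leq2\varepsilon_j$. For large $j$, (B) provides an interior ball of radius $\sqrt{2n+1}$ tangent at $x$. By the avoidance principle, $a_j\Omega_0$ contains the concentric unit ball. The centres of these balls are bounded, which contradicts (A).
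\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blowdown}]
Let $\tilde M_s=\partial\tilde\Omega_s$ be the rescaled flow centred at $(0,0)$. By Lemma \ref{lem:distance} and \eqref{eq:interior}, for all sufficiently negative $s$ we have, with constants independent of $s$,
\begin{equation}\label{eq:uniform}
B(0,c)\subset\tilde\Omega_s,\qquad\dist(0,\tilde M_s)\leq C,\qquad|A|\leq C(1+|x|)^3.
\end{equation}
It follows that $\Theta_p(\tilde M_s)$ stays bounded as $s\to-\infty$. By Theorem \ref{thm:convex}, the function
\[\mathcal D(s):=\int_{\tilde M_s}u^{p-1}(u-G)^2e^{-q}\,d\mu\]
is integrable near $-\infty$.

Set $s_j:=\log a_j$ and pass to a subsequence so that $\tilde\Omega_{s_j}$ converges locally in the Hausdorff sense to a closed convex set $K$. By \eqref{eq:uniform}, $K$ contains $B(0,c)$ and is not all of $\mathbb{R}^{n+1}$. For $s<s'$, the Gaussian volume of the symmetric difference of $\tilde\Omega_s$ and $\tilde\Omega_{s'}$ is at most
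\[\int_s^{s'}\!\int_{\tilde M_\tau}|u-G|\,e^{-q}\,d\mu\,d\tau\leq C(s'-s)^{\frac12}\Big(\int_s^{s'}\mathcal D(\tau)\,d\tau\Big)^{\frac12}.\]
Hence $\tilde\Omega_{s_j'}\to K$ whenever $s_j'-s_j$ is bounded. In particular,
\[a_j\Omega_{a_j^{-2}t}\to\sqrt{-2t}\,K\qquad\text{for every }t<0.\]

It remains to identify $K$. Choose $s_j'\in[s_j,s_j+1]$ such that $\mathcal D(s_j')\to0$. By \eqref{eq:weights} and \eqref{eq:uniform}, the $L^2$-norm of $1-Q_p(\lambda/u)$ over $\tilde M_{s_j'}\cap B(0,R)$ tends to zero for every $R$. Near any point of $\partial K$ the hypersurfaces $\tilde M_{s_j'}$ are graphs of convex functions $w_j$ with uniformly bounded Hessians. These converge in $C^1$, and weakly-$*$ in $W^{2,\infty}$, to the function whose graph is $\partial K$. Each $\sigma_k(\lambda)$ is a linear combination of minors of $D^2w_j$ with coefficients that are continuous in $Dw_j$, and minors are weakly-$*$ continuous. Thus $\partial K$ is locally $C^{1,1}$ and satisfies $Q_p(\lambda/u)=1$ almost everywhere. It is smooth by Proposition \ref{prop:regularity}, and is therefore a sphere or cylinder by Lemma \ref{lem:shrinkers}.
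\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
Let $\Sigma$ denote the round shrinker. Any sphere enclosing the origin is a time slice of a rescaled flow which encloses the origin at all earlier times and converges to $\Sigma$ as $s\to-\infty$. By Theorem \ref{thm:convex}, $\Lambda_p(B)=\Theta_p(\Sigma)$.

Now evolve $\partial\Omega$ by the $\gamma_p$-flow and rescale about its extinction point and time. By (D), $\tilde M_s\to\Sigma$ smoothly as $s\to\infty$. If $s_0$ is the initial time, Theorem \ref{thm:convex} gives
\[\Lambda_p(\Omega)\geq\Theta_p(\tilde M_{s_0})\geq\Theta_p(\Sigma).\]
In case of equality, $u=G$ for all $s\geq s_0$, so $\tilde M_{s_0}=\Sigma$.
\end{proof}

\appendix

\section{Regularity of convex shrinkers}\label{app:regularity}

The shrinker equation for $\gamma_p$ is convex in the principal radii, but on a weakly convex hypersurface these may be infinite. We get around this by an inversion.

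\begin{proposition}\label{prop:regularity}
Let $0<p<1$ and let $K$ be a closed convex set with the origin in its interior. If $\partial K$ is locally $C^{1,1}$ and $Q_p(\lambda/u)=1$ almost everywhere, then $\partial K$ is smooth.
\end{proposition}

\begin{proof}
Fix $\bar x\in\partial K$, and invert in the sphere of radius $R$ about $y:=\bar x+R\nu(\bar x)$. The principal curvatures $\hat\lambda$ of the image are related to those of $\partial K$ by
\[\lambda_i=\theta\hat\lambda_i-\varepsilon,\qquad\theta:=\frac{R^2}{|x-y|^2},\qquad\varepsilon:=\frac{2(y-x)\cdot\nu}{|x-y|^2}.\]
At $\bar x$ we have $\theta=1$ and $\varepsilon=2/R$. Near $\bar x$ the image is therefore a $C^{1,1}$ hypersurface whose principal curvatures lie between two positive constants. Its Gauss map is locally bi-Lipschitz, and its support function $h$ is $C^{1,1}$ on an open subset of $S^n$. Writing $\bar g$ and $\bar\nabla$ for the metric and connection of $S^n$, the tensor $r:=\bar\nabla^2h+h\bar g$ has eigenvalues $\hat\lambda_i^{-1}$ almost everywhere.

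Substituting into $Q_p(\lambda/u)=1$ gives an equation of the form
\begin{equation}\label{eq:inverted}
\sum_{k=1}^n\hat d_k\,\sigma_k(r^{-1})=1-\hat d_0,
\end{equation}
where the $\hat d_k$ are smooth functions of $\theta/u$ and $\varepsilon/u$. For $k\geq1$, the value of $\hat d_k$ at $\bar x$ tends to $d_ku^{-k}$ as $R\to\infty$, and this is positive since $p<1$. We fix $R$ so large that $\hat d_1,\dots,\hat d_n$ are positive near $\bar x$. The coefficients are smooth functions of the point of $S^n$, $h$ and $\bar\nabla h$, so in particular they are Lipschitz.

The function $r\mapsto\sigma_k(r^{-1})$ is convex on positive matrices, being a convex symmetric function of the eigenvalues. After a change of sign, \eqref{eq:inverted} is thus concave and uniformly elliptic on a compact convex set of positive matrices containing the range of $r$. Taking the infimum of its tangent affine functions over this set, we extend the operator to a concave, uniformly elliptic one on all symmetric matrices. A $W^{2,\infty}$ solution of such an equation is a viscosity solution, so the Evans-Krylov theorem, in the form of \cite[Theorems 6.6 and 8.1]{CC95}, implies $h\in C^{2,\beta}$ for some $\beta>0$. The Schauder estimates applied to \eqref{eq:inverted} then show that $h$ is smooth. Hence $\partial K$ is smooth near $\bar x$.
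\end{proof}

\end{document}
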